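\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Sph}{\widehat{\bf C}}
\newcommand{\Om}{\Omega}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Wc}{{\mathcal W}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Fc}{{\mathcal F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tth}{\tilde\theta}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bx}{\hspace{10mm}$\Box$\par\medskip}
\newcommand{\SECT}[2]{\section*{\centerline{\normalsize\bf #1}}
\setcounter{section}{#2}\setcounter{theorem}{0}\setcounter{equation}{0}}

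\begin{document}
\centerline{\large\bf Local approximations and a geometric characterization}
\vspace*{4mm}
\centerline{\large\bf of planar Sobolev extension domains of order $s>1$}
\vspace*{10mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We characterize geometrically the planar Jordan domains which have the
extension property for the Sobolev--Slobodeckij space $W^s_p$, $s>1$,
$1<p<\infty$. Depending on $s$ and $p$, the answer is measure density together
with a dimension bound for the narrow parts of curves in the domain, the
quasidisk condition, or a condition on curves in the complement.
\end{abstract}

\SECT{1. Main definitions and results.}{1}

We study the following problem: on which domains $\Om\subset\R^2$ is every
function of a given Sobolev class the restriction of a function of the same
class on the whole plane?

Let $1<p<\infty$ and $s=m+\sigma$, where $m$ is an integer and $0\le\sigma<1$.
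For a measurable set $U$ we put
$$
[g]_{\sigma,U}:=\left(\int_U\int_U
\frac{|g(z)-g(w)|^p}{|z-w|^{2+\sigma p}}\,dz\,dw\right)^{1/p}
\quad(\sigma>0),\qquad [g]_{0,U}:=\|g\|_{L_p(U)}.
$$
The space $W^s_p(\Om)$ consists of all $u\in W^m_p(\Om)$ with
$[\nabla^mu]_{\sigma,\Om}<\infty$. It is normed by
$\|u\|_{W^m_p(\Om)}+[\nabla^mu]_{\sigma,\Om}$. We call $\Om$ a
{\it $W^s_p$-extension domain} if $W^s_p(\R^2)|_\Om=W^s_p(\Om)$. We write
$d(z):=\dist(z,\partial\Om)$.

Let us recall what is known for bounded simply connected domains. The
$W^1_2$-extension domains are the quasidisks (Gol'dshtein, Latfullin and
Vodop'yanov \cite{GLV}, Jones \cite{J}). For $p>2$, the $W^1_p$-extension
domains are those in which any two points $x,y$ can be joined by a curve
$\gamma$ with
\begin{equation}\label{subh}
\int_\gamma d(z)^{\alpha-1}|dz|\le C|x-y|^\alpha,\qquad \alpha=\frac{p-2}{p-1}
\end{equation}
(Buckley and Koskela \cite{BK2}, Shvartsman \cite{S2}). Shvartsman and Zobin
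\cite{SZ} proved that the same answer holds for $W^m_p$, $p>2$, for every
integer $m\ge1$. For first order spaces with exponent below $2$ the answer is
due to Koskela, Rajala and Zhang.

\begin{theorem}[\cite{KRZ}]\label{KRZ}
Let $1<q<2$. A bounded simply connected domain $\Om\subset\R^2$ is a
$W^1_q$-extension domain if and only if any $a,b\in\R^2\setminus\Om$ can be
joined by a curve $\gamma\subset\R^2\setminus\Om$ with
\begin{equation}\label{ext}
\int_\gamma d(z)^{1-q}|dz|\le C|a-b|^{2-q}.
\end{equation}
\end{theorem}

A bounded domain $\Om$ is called {\it regular} if $|\Om\cap B(x,r)|\ge cr^2$
for all $x\in\Om$ and $0<r\le1$. Haj{\l}asz, Koskela and Tuominen \cite{HKT}
showed that extension domains of integer order are regular. Zhou \cite{Z}
proved that for $0<s<1$ regularity is necessary and sufficient.

In the remaining cases much less is known. Quasidisks are extension domains for
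all orders; see \cite{J} for integer and \cite{PS,Pr} for non-integer $s$.
Christ \cite{Ch} obtained the converse for $W^2_1$ and for some conformally
critical spaces defined by maximal functions. The problem of describing
fractional extension domains is recorded in \cite[Section 5]{DPV}. To our
knowledge, no geometric characterization has been found for non-integer $s>1$,
or for integer $s\ge2$ and $1<p\le2$. We give one in all of these cases. From
now on
$$
s=m+\sigma>1,\qquad t:=1+\sigma .
$$

The first result needs a substitute for \eqref{subh} which makes sense for
exponents larger than $1$. By $\gamma[x,y]$ we denote the subarc of an arc
$\gamma$ with endpoints $x,y$.

\begin{definition}\label{index}
Let $\beta\ge0$. An arc $\gamma\subset\Om$ is a $(\beta,C)$-arc if for all
$x,y\in\gamma$:

(i) $\diam\gamma[x,y]\le C|x-y|$;

(ii) for $0<\rho\le|x-y|$, the set $\{z\in\gamma[x,y]:d(z)\le\rho\}$ can be
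covered by at most $C(|x-y|/\rho)^\beta$ discs of radius $\rho$.

\noindent The index $\beta(\Om)\in[0,\infty]$ is the infimum of those $\beta$
for which there is $C$ such that any two points of $\Om$ lie on a
$(\beta,C)$-arc.
\end{definition}

Thus $\beta(\Om)$ measures the dimension of the narrow passages which one
cannot avoid when moving in $\Om$.

\begin{theorem}\label{T1}
Let $\sigma>0$ and $tp>2$. A Jordan domain $\Om$ is a $W^s_p$-extension domain
if and only if it is regular and
$$
\beta(\Om)<\frac{tp-2}{p-1}.
$$
\end{theorem}

\begin{theorem}\label{T2}
Let $tp\le2\le sp$. A Jordan domain is a $W^s_p$-extension domain if and only
if it is a quasidisk.
\end{theorem}

\begin{theorem}\label{T3}
Let $sp<2$. A Jordan domain is a $W^s_p$-extension domain if and only if it
satisfies condition \eqref{ext} with $q=sp$, that is, if and only if it is a
$W^1_{sp}$-extension domain.
\end{theorem}

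These theorems cover every pair $s>1$, $1<p<\infty$ except $\sigma=0$, $p>2$,
which is the case of \cite{SZ}. For integer orders the Jordan property need not
be assumed.

\begin{corollary}\label{Cor}
Let $m\ge2$ be an integer and $1<p\le2$. A bounded simply connected planar
domain is a $W^m_p$-extension domain if and only if it is a quasidisk.
\end{corollary}

\begin{remark}
{\rm The bound in Theorem \ref{T1} exceeds $1$ exactly when $\sigma p>1$. By
Theorem \ref{geo}(ii) below, a quasiconvex Jordan domain has $\beta(\Om)\le1$.
Hence for $\sigma p>1$ every regular quasiconvex Jordan domain is an extension
domain. An outward cusp shows that regularity does not follow from the bound on
the index.

In this range the Jordan assumption cannot be dropped. The slit disc has
infinite index, but it is a $W^{1+\sigma}_p$-extension domain. Indeed,
$\nabla u$ has equal traces on the two sides of the diameter containing the
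slit, so the jump of $u$ is constant along that diameter and therefore zero.}
\end{remark}

Our starting point is Shvartsman's extension method for regular sets \cite{S1}.
It assigns to each Whitney square of the complement a nearby subset of $\Om$ of
comparable area, a ``reflected quasi-cube'', so that these subsets have bounded
overlap. It then glues together almost best polynomial approximations on them.
The method needs no connectivity, and it gives the following criterion. Here
$\Pc_m$ is the space of polynomials of degree at most $m$, and $Q(x,r)$ is the
square with center $x$ and side $2r$.

\begin{theorem}[{\cite[Theorem 1.6 and Remark 1.7]{S1}}]\label{Sh}
Let $\Om$ be regular and $\sigma>0$. A function $u\in L_p(\Om)$ extends to a
function in $W^s_p(\R^2)=B^s_{pp}(\R^2)$ if and only if
$$
\int_0^1\int_\Om\ \inf_{P\in\Pc_m}\|u-P\|^p_{L_p(\Om\cap Q(x,r))}\,dx\,
\frac{dr}{r^{sp+3}}<\infty .
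$$
The extension is given by a bounded linear operator.
\end{theorem}

So the problem is to decide when the intrinsic norm controls these local
approximations. In Section 3 we show that it does under each of our three
conditions. Section 2 contains the geometric tools.

Necessity is proved in Sections 4 and 5. The usual test functions, cut-offs
multiplied by the characteristic function of a component of $\Om\cap B$, are
not available here. Their gradients jump between neighboring components, and
the nonlocal seminorm sees the jump. We use instead branches of
$\arg\frac{z-a}{z-b}$ with $a,b\notin\overline\Om$. They jump across thin parts
of the complement, but their gradients do not. The resulting local lower bounds
are summed with the help of disjoint sets of comparable area, as in \cite{S1}.

Several other ideas are borrowed. Slicing a domain along a geodesic goes back
to \cite{BK1,BK2}, and the role of the complement is taken from \cite{KRZ}. The
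sum of small jumps in Section 5 is modeled on Whitney's example \cite{W}.

\SECT{2. Hyperbolic geodesics and separating sets.}{2}

We identify $\R^2$ with the complex plane and let $\Sph$ be the Riemann sphere.
In what follows $\Om$ is a Jordan domain, dilated so that $\diam\Om=1$, and
$D:=\Sph\setminus\overline\Om$. Constants, including those hidden in
$\lesssim$ and $\approx$, depend only on $\Om,s,p$ and on fixed auxiliary
parameters. Squares are closed, $\ell_Q$ is the side of $Q$, and $\lambda Q$ is
the concentric square of side $\lambda\ell_Q$. The mean of $g$ over $U$ is
$g_U$, and $M$ is the Hardy--Littlewood maximal operator.

Suppose that $U\subset V$, $\diam V\lesssim r$ and $|U|\gtrsim r^2$. By
Jensen's inequality, for $0<\tau<1$,
\begin{equation}\label{osc}
|g-g_U|_V\lesssim r^{-2/p}\|g-g_U\|_{L_p(V)}\lesssim r^{\tau-2/p}[g]_{\tau,V}.
\end{equation}
By the Brudnyi--Ganzburg inequality \cite{BG},
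\begin{equation}\label{BG}
\sup_V|P|\lesssim r^{-2/p}\|P\|_{L_p(U)},\qquad P\in\Pc_m.
\end{equation}

\begin{theorem}[{\cite[Corollary 4.18 and Theorem 4.20]{Po}}]\label{geo}
Let $\gamma$ be a hyperbolic geodesic arc in a bounded Jordan domain $G$, and
let $\Gamma\subset G$ be a curve with the same endpoints. Then:

(i) $\Gamma$ meets $B(z,C_0\dist(z,\partial G))$ for every $z\in\gamma$;

(ii) $\diam\gamma\le C_0\diam\Gamma$, and the same holds for lengths.
\end{theorem}

A M\"obius map with pole in $\Om$ takes $D$ onto a bounded Jordan domain and is
bi-Lipschitz on bounded subsets of $D$. So, with $C_0$ depending on $\Om$, the
theorem applies to geodesics of $D$ whose endpoints satisfy $d\le2$, in the
following form: (i) holds whenever $d(z)\le3$, and
\begin{equation}\label{GH}
\min(1,\diam\gamma)\le C_0\diam\Gamma .
\end{equation}

Let $G$ be one of the domains $\Om,D$, and let $G'$ be the other. Let $a,b$ be
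distinct finite points of $G$. Eilenberg's theorem \cite{E} states that a
compact set $K\subset\Sph\setminus\{a,b\}$ separates $a$ from $b$ if and only
if $\arg\frac{z-a}{z-b}$ has no continuous branch on $K$. Thus there is a
branch $\theta_{ab}$ on a neighborhood of $\overline{G'}$. If $Y\subset\Sph$ is
the inside or the outside of a circle and $a,b\notin Y$, there is also a branch
$\tth_{ab}$ on $Y$. The difference $\theta_{ab}-\tth_{ab}$ is locally constant
on $\overline{G'}\cap Y$, with values in $2\pi{\bf Z}$.

\begin{lemma}\label{sep}
Let $Y'\subset Y$ be a compact set which meets every curve in $G$ from $a$ to
$b$. Then every neighborhood of $Y'$ contains two points of $G'\cap Y$ at which
$\theta_{ab}-\tth_{ab}$ takes different values.
\end{lemma}
{\bf Proof.} The set $\overline{G'}\cup Y'$ separates $a$ from $b$. If
$\theta_{ab}-\tth_{ab}$ were equal to a constant $c$ on $\overline{G'}\cap Y'$,
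then $\theta_{ab}$ and $\tth_{ab}+c$ would together form a continuous branch on
this set. So two different values occur on $\overline{G'}\cap Y'$, and hence at
nearby points of $G'$.\bx

We also need a standard self-improvement argument.

\begin{lemma}\label{self}
Let $\alpha>0$. Let $\Fc$ be a family of dyadic subsquares of a dyadic square
$K$ which contains the parent of each of its members other than $K$. Suppose
that
$$
\sum_{Q\in\Fc,\ Q\subset K'}\ell_Q^\alpha\le A\,\ell_{K'}^\alpha
\qquad\text{for all }K'\in\Fc .
$$
Then $\Fc$ has at most $A\,2^{j(\alpha-\ve)}$ members of side $2^{-j}\ell_K$,
where $\ve=\ve(A)>0$.
\end{lemma}
{\bf Proof.} Let $N_j$ be the number in question, and put
$R_j:=\sum_{i\ge j}N_i2^{-i\alpha}$. Summing the hypothesis over the $K'$ of
side $2^{-j}\ell_K$ gives $R_j\le A(R_j-R_{j+1})$. Hence
$R_j\le A(1-1/A)^j$.\bx

\SECT{3. Estimates of local approximations: proofs of sufficiency.}{3}

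For $\sigma=0$ the sufficiency in Theorem \ref{T2} is Jones' theorem \cite{J}.
So in this section $\sigma>0$. Fix $u\in W^s_p(\Om)$, and for a dyadic square
$Q$ put
$$
E(Q):=\inf_{P\in\Pc_m}\|u-P\|_{L_p(\Om\cap3Q)} .
$$
If $x\in Q$ and $r\le\ell_Q$, then $Q(x,r)\subset3Q$. Hence, for regular $\Om$,
Theorem \ref{Sh} reduces the extension property to the inequality
\begin{equation}\label{goal}
\sum_{\ell_Q\le1}\ell_Q^{-sp}E(Q)^p\lesssim[\nabla^mu]^p_{\sigma,\Om}.
\end{equation}
Given $0<\tau<\sigma$ and a large constant $\lambda$, we set
$e_Q:=\ell_Q^{\tau-\sigma}[\nabla^mu]_{\tau,\Om\cap\lambda Q}$. The sum of
$\ell_Q^{(\tau-\sigma)p}$ over all $Q$ with $z,w\in\lambda Q$ is at most
$C|z-w|^{(\tau-\sigma)p}$. Therefore
\begin{equation}\label{esum}
\sum_Qe_Q^p\lesssim[\nabla^mu]^p_{\sigma,\Om}.
\end{equation}
In particular, \eqref{goal} follows from the local estimate
\begin{equation}\label{loc}
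E(Q)\lesssim\ell_Q^{s}\,e_Q .
\end{equation}

\begin{proposition}\label{P1}
If $\Om$ is regular, $tp>2$ and $\beta(\Om)<(tp-2)/(p-1)$, then \eqref{loc}
holds for suitable $\tau$ and $\lambda$.
\end{proposition}
{\bf Proof.} Choose $\beta$, $C_*$ and $\tau\in(0,\sigma)$ so that any two
points lie on a $(\beta,C_*)$-arc and
\begin{equation}\label{kap}
\kappa:=1+\tau-2/p>\beta(1-1/p).
\end{equation}
Since $\kappa>0$, we may assume that $u\in C^{m-1}(\Om)$. For $z\in\Om$ and a
symmetric $m$-tensor $A$, let $T^A_z\in\Pc_m$ be the polynomial which has the
same derivatives of order less than $m$ as $u$ at $z$, and has
$\nabla^mT^A_z=A$.

Fix $x\in\Om$, $r\le5$ and $y\in\Om\cap B(x,r)$. Let $\gamma$ be a
$(\beta,C_*)$-arc from $x$ to $y$. Put $\rho_j:=2^{-j}C_*r$,
$B_0:=B(x,2\rho_0)$ and $\|P\|:=\sup_{B_0}|P|$.

We build generations of subarcs. Generation $0$ consists of $\gamma$. An arc
$I$ of generation $j$ is {\it active} if it contains a point with
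$d\le2\rho_j$, and only active arcs have children. If $I$ is active and
$\diam I\le\rho_{j+1}$, its only child is $I$. Otherwise we cut $I$ into
consecutive arcs with diameters between $\rho_{j+1}/2$ and $\rho_{j+1}$. (Cut
off arcs of diameter $\rho_{j+1}/2$, and attach the remainder to the last one.)
The process stops, because $d$ is bounded below on $\gamma$.

An arc of generation $j$ has diameter at most $\rho_j$, and at least $\rho_j/2$
unless it is all of $\gamma$. By Definition \ref{index}(i), the initial points
of these arcs are $\rho_j/(2C_*)$-separated. So each active arc has boundedly
many children. By Definition \ref{index}(ii), generation $j$ has at most
$C2^{j\beta}$ active arcs, and hence at most $C2^{j\beta}$ arcs in all.

For an arc $I=\gamma[z,z']$ of generation $j$ we put
$$
B_I:=B(z,2\rho_j),\quad A_I:=(\nabla^mu)_{\Om\cap B_I},\quad
\eta_I:=[\nabla^mu]_{\tau,\Om\cap B_I},\quad R_I:=T^{A_I}_z-T^{A_I}_{z'}.
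$$
Note that $R_I\in\Pc_{m-1}$. If $J$ is a child of $I$, then $B_J\subset B_I$.
By regularity and \eqref{osc}, $|A_I-A_J|\lesssim\rho_j^{\tau-2/p}\eta_I$. For
a fixed tensor $A$ the differences $T^A_z-T^A_{z'}$ telescope along the
children. Replacing $A$ by $A'$ changes such a difference by at most
$C|A-A'|\,|z-z'|\,r^{m-1}$ in norm. Thus for active $I$
$$
\Big\|R_I-\sum_{J\text{ a child of }I}R_J\Big\|
\lesssim r^{m-1}\rho_j^\kappa\,\eta_I .
$$
If $I$ is not active, then $B_I\subset\Om$. The Morrey embedding on this disc
gives $\sup_{B_I}|R_I|\lesssim\rho_j^{m-1+\kappa}\eta_I$. Since $R_I$ has
degree at most $m-1$, we get $\|R_I\|\lesssim r^{m-1}\rho_j^\kappa\eta_I$.

The discs $B_I$ of one generation lie in $B_0$ and have bounded overlap. Adding
the above estimates, and using H\"older's inequality in each generation, we
obtain from \eqref{kap}
$$
\|R_\gamma\|\lesssim r^{m-1}\sum_{j\ge0}\rho_j^\kappa\,2^{j\beta(1-1/p)}
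[\nabla^mu]_{\tau,\Om\cap B_0}
\lesssim r^{m+\tau-2/p}[\nabla^mu]_{\tau,\Om\cap B_0}.
$$
Now $R_\gamma(y)=T_x^{A_\gamma}(y)-u(y)$, and the polynomial $T_x^{A_\gamma}$
does not depend on $y$. Taking $x\in\Om\cap3Q$ and $r=5\ell_Q$ gives
\eqref{loc}.\bx

The other two cases concern John domains. Recall that $\Om$ is a John domain if
every $x\in\Om$ can be joined to a fixed point by an arc $\gamma\subset\Om$
with ${\rm length}\,\gamma[x,z]\le Cd(z)$ for all $z\in\gamma$. Following this
arc, we see that
\begin{equation}\label{inner}
\text{the component of $\Om\cap B(x,\rho)$ containing $x$ has area }
\gtrsim\rho^2,\qquad \rho\le1 .
\end{equation}
In particular, $\Om$ is regular.

\begin{lemma}\label{Poin}
Let $\Om$ be a John domain and let $U\subset\Om\cap B(x,\rho)$. Suppose that
any two points of $U$ can be joined in $\Om$ by a curve of diameter
$\lesssim\rho$. Then
$$
\|v-v_U\|_{L_p(U)}\lesssim\rho\,\|\nabla v\|_{L_p(\Om\cap B(x,C\rho))},
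\qquad v\in W^1_p(\Om).
$$
\end{lemma}
{\bf Proof.} The geodesic $\gamma$ joining $y,y'\in U$ has diameter
$\lesssim\rho$ by Theorem \ref{geo}. By \cite[Theorem 4.1]{GHM}, each
$z\in\gamma$ cuts it into two arcs, the shorter of which has length
$\lesssim d(z)$. The usual chain of Whitney squares along $\gamma$ gives, at
Lebesgue points,
$$
|v(y)-v(y')|\lesssim\int_{\Om\cap B(x,C\rho)}|\nabla v(z)|
\left(\frac1{|z-y|}+\frac1{|z-y'|}\right)dz .
$$
It remains to integrate in $y,y'$ and apply Young's inequality.\bx

The extension property in the next case is known \cite{Pr}. We include the
short proof.

\begin{proposition}\label{P2}
If $\Om$ is a quasidisk, then \eqref{loc} holds.
\end{proposition}
{\bf Proof.} A quasidisk is a John domain in which any $y,y'$ can be joined by
an arc of diameter $\lesssim|y-y'|$, see \cite{GH}. Let $x\in\Om\cap3Q$ and
$\Om_j:=\Om\cap B(x,5C^j\ell_Q)$, with $C$ from Lemma \ref{Poin}. Starting with
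$j=m$, choose $P\in\Pc_m$ so that $\nabla^j(u-P)$ has mean zero on $\Om_j$ for
$0\le j\le m$. Then Lemma \ref{Poin} and \eqref{osc} give
$$
\|u-P\|_{L_p(\Om_0)}\lesssim\ell_Q^m\|\nabla^m(u-P)\|_{L_p(\Om_m)}
\lesssim\ell_Q^{m+\tau}[\nabla^mu]_{\tau,\Om_m}.\hspace{10mm}\Box
$$

\begin{proposition}\label{P3}
Let $q:=sp<2$, so that $m=1$. If $\Om$ is a $W^1_q$-extension domain, then it
is regular and \eqref{goal} holds.
\end{proposition}
{\bf Proof.} The Sobolev--Poincar\'e inequality with exponents
$(\frac{2q}{2-q},q)$ holds on $\Om$. So $\Om$ is a John domain by \cite{BK1}.

Let $K$ be a dyadic square with $\ell_K\le1$. By a {\it piece} of $K$ we mean a
component of $\Om\cap{\rm int}\,9K$ which meets $3K$. By \eqref{inner}, pieces
have area $\gtrsim\ell_K^2$, so $K$ has boundedly many of them. If
$K'\subset K$, then each piece of $K'$ lies in a piece of $K$. If $\ell_K=1$,
there is at most one piece. Let $\Sc(K)$ be the family of dyadic squares
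$Q\subset K$ such that $3Q$ meets two different pieces of $K$. We claim that
\begin{equation}\label{two}
\sum_{Q\in\Sc(K)}\ell_Q^{2-q}\lesssim\ell_K^{2-q}.
\end{equation}

Let $\varphi$ be a cut-off function supported in ${\rm int}\,9K$, with
$\varphi=1$ on $5K$ and $|\nabla\varphi|\lesssim1/\ell_K$. For each piece $U$
of $K$, the function $\varphi\chi_U\in W^1_q(\Om)$ has an extension $F_U$ with
$\|\nabla F_U\|_{L_q}^q\lesssim\ell_K^{2-q}$. Let $Q\in\Sc(K)$, and let $U$ be
a piece which meets $3Q$. By \eqref{inner}, $F_U$ takes each of the values $0$
and $1$ on a subset of $5Q$ of area $\gtrsim\ell_Q^2$. The Poincar\'e
inequality on $5Q$ shows that $M(\nabla F_U)\gtrsim1/\ell_Q$ on $Q$. Summing a
geometric series, we get
$$
\sum_{Q\in\Sc(K)}\ell_Q^{-q}\chi_Q\lesssim\sum_UM(\nabla F_U)^q\quad\text{a.e.}
$$
Now \eqref{two} follows from the maximal theorem.

The family $\Sc(K)$ is closed under passing to parents inside $K$. If
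$Q\in\Sc(K)$ and $Q\subset K'\subset K$, then $Q\in\Sc(K')$. So Lemma
\ref{self} applies, and for some $\ve>0$
\begin{equation}\label{twoe}
\sum_{Q\in\Sc(K)}(\ell_Q/\ell_K)^{2-q-\ve}\lesssim1 .
\end{equation}

By Lemma \ref{Poin} and \eqref{osc}, for each piece $U$ of $K$ there is an
affine function $P_U$ with $\|u-P_U\|_{L_p(U)}\lesssim\ell_K^se_K$. If $U'$ is
the piece of the parent $K'$ which contains $U$, then \eqref{BG} gives
$$
\sup_{3K}|P_U-P_{U'}|\lesssim\ell_K^{s-2/p}(e_K+e_{K'}).
$$
Given $Q$, let $K_Q\supset Q$ be the smallest dyadic square with
$Q\notin\Sc(K_Q)$. All pieces of $Q$ lie in one piece $U_*$ of $K_Q$. Comparing
$u$ with $P_{U_*}$ on each of them, we find
$$
E(Q)\lesssim\ell_Q^{2/p}\sum_{Q\subset K\subset K_Q}\ell_K^{s-2/p}e_K .
$$
H\"older's inequality with the weights $(\ell_K/\ell_Q)^\ve$ then yields
$$
\sum_Q\ell_Q^{-sp}E(Q)^p\lesssim
\sum_Ke_K^p\sum_{Q:\ Q\subset K\subset K_Q}(\ell_Q/\ell_K)^{2-q-\ve}.
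$$
In the inner sum, either $Q=K$ or $Q\in\Sc(K')$ for a child $K'$ of $K$. Thus
\eqref{goal} follows from \eqref{twoe} and \eqref{esum}.\bx

Together with Theorems \ref{KRZ} and \ref{Sh}, these three propositions prove
the sufficiency parts of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\SECT{4. Separating annuli and the exterior of an extension domain.}{4}

In this section and the next, $\Om$ is a $W^s_p$-extension domain and $q:=sp$.
We write $\Ac(z,\rho):=\{w:\rho<|w-z|<2\rho\}$.

\begin{lemma}\label{hom}
Every $u\in W^s_p(\Om)$ has an extension $F\in W^m_{p,\,loc}(\R^2)$ with
$[\nabla^mF]_{\sigma,\R^2}\lesssim[\nabla^mu]_{\sigma,\Om}$.
\end{lemma}
{\bf Proof.} By the open mapping theorem, extensions can be chosen with
controlled norm. Let $k$ be the largest integer less than $s$. Then the
embedding $W^s_p(\Om)\subset W^k_p(\Om)$ is compact, and the seminorm
$[\nabla^m\cdot\,]_{\sigma,\Om}$ vanishes exactly on $\Pc_k$. The usual
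compactness argument gives $P\in\Pc_k$ with
$\|u-P\|_{W^s_p(\Om)}\lesssim[\nabla^mu]_{\sigma,\Om}$. Extend $u-P$ and add
$P$.\bx

Let $\Ac=\Ac(z,\rho)$ and $w\in W^m_1(\Ac)$. The Poincar\'e inequality on $\Ac$
and the one-dimensional Sobolev inequality on circles provide $T\in\Pc_{m-1}$
such that
\begin{equation}\label{circ}
\frac1\rho\int_\rho^{2\rho}\sup_{|\zeta-z|=\xi}\ \sum_{j<m}\rho^j
|\nabla^j(w-T)(\zeta)|\,d\xi\lesssim\rho^m|\nabla^mw|_\Ac .
\end{equation}
Here we use representatives which are absolutely continuous on almost every
circle.

\begin{proposition}\label{reg}
If $\sigma>0$, then $\Om$ is regular.
\end{proposition}
{\bf Proof.} Let $x\in\Om$ and $\rho<1/4$. Choose a path in $\Om$ from $x$ to a
point outside $B(x,2\rho)$, and let $\zeta(\xi)$ be its first point at distance
$\xi$ from $x$. Put $N:=1+\dim\Pc_m$. Take
$\varphi_1,\dots,\varphi_N\in C_0^\infty(\rho,2\rho)$ with disjoint supports
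and derivatives of order $j$ bounded by $C\rho^{-j}$, such that $\varphi_i=1$
on an interval $I_i$ of length $\rho/(2N)$. Let $\mu_i(F)$ be the mean of
$F(\zeta(\xi))$ over $I_i$.

There is a unit vector $(c_i)$ such that $\sum c_i\mu_i$ vanishes on $\Pc_m$.
Put $u(z):=\sum c_i\varphi_i(|z-x|)$. Then
$$
[\nabla^mu]^p_{\sigma,\Om}\lesssim\int_{\Om\cap B(x,2\rho)}\int_{\R^2}
\frac{\rho^{-mp}\min(1,|z-w|/\rho)^p}{|z-w|^{2+\sigma p}}\,dw\,dz
\lesssim\rho^{-sp}|\Om\cap B(x,2\rho)| .
$$
Let $F$ be the extension from Lemma \ref{hom}, so that $\mu_i(F)=c_i$. Subtract
from $F$ a polynomial whose $m$-th gradient is $(\nabla^mF)_{\Ac(x,\rho)}$, and
apply \eqref{circ} and \eqref{osc}. For some $T\in\Pc_m$ we obtain
$$
1=\sum_ic_i\mu_i(F-T)\lesssim\rho^{s-2/p}[\nabla^mF]_{\sigma,\R^2}
\lesssim\rho^{-2/p}|\Om\cap B(x,2\rho)|^{1/p}.\hspace{10mm}\Box
$$

Now fix distinct finite points $a,b\in D$, and put $r:=|a-b|$.

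\begin{definition}
The annulus $\Ac(z,\rho)$ is called separating if one of the following holds:

(i) $a,b\notin B(z,4\rho)$, and every curve in $D$ from $a$ to $b$ meets
$B(z,\rho/2)$;

(ii) $a,b\in B(z,\rho/2)$, and every curve in $D$ from $a$ to $b$ leaves
$B(z,4\rho)$.

\noindent A family of separating annuli $\Ac_i=\Ac(z_i,\rho_i)$ is called
admissible if there are pairwise disjoint sets $H_i\subset B(z_i,C\rho_i)$ with
$|H_i|\gtrsim\rho_i^2$.
\end{definition}

For $P\in\Pc_{m-1}$ the function $g:=\nabla^m(\theta_{ab}P)$ does not depend on
the branch of the argument. So it is smooth on $\R^2\setminus\{a,b\}$. Put
$$
X:=\{z:\ |z-a|\ge d(a)/9,\ \ |z-b|\ge d(b)/9\}\supset\Om .
$$

\begin{lemma}\label{key}
For every admissible family and every $P\in\Pc_{m-1}$,
$$
\sum_i\rho_i^{2-q}\sup_{\Ac_i}|P|^p\lesssim[g]^p_{\sigma,X}.
$$
\end{lemma}
{\bf Proof.} The function $\theta_{ab}P$ is smooth near $\overline\Om$. Let $F$
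be the extension of its restriction to $\Om$ given by Lemma \ref{hom}, and put
$f:=\nabla^mF-g$. Then $f=0$ on $\Om$ and
$[f]_{\sigma,X}\lesssim[g]_{\sigma,X}$.

Let $\Ac=\Ac(z,\rho)$ be separating. In case (i) take $Y=B(z,4\rho)$ and
$Y'=\overline B(z,\rho/2)$. In case (ii) take
$Y=\Sph\setminus\overline B(z,\rho/2)$ and $Y'=\Sph\setminus B(z,4\rho)$. By
Lemma \ref{sep}, $\theta_{ab}-\tth_{ab}$ takes two values $c_1\ne c_2$ at
points of $\Om$ close to $Y'$. A path in $\Om$ joining these points must leave
$Y$, so its initial and final parts both cross $\Ac$. Hence every circle of
$\Ac$ centered at $z$ contains, for $k=1,2$, a point of $\Om$ near which
$\theta_{ab}-\tth_{ab}=c_k$.

In particular $\rho\le1$. Since $\Ac$ meets $\Om$ and
$\dist(\Ac,\{a,b\})\ge\rho/2$, we also have $\Ac\subset X$.

Apply \eqref{circ} to $w:=F-\tth_{ab}P$, for which $\nabla^mw=f$. Choose a
circle on which the supremum in \eqref{circ} does not exceed its mean. Near the
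two points found above, $w=c_kP$. Thus the jet of the polynomial $c_kP-T$ at
one point is controlled, and $\sup_\Ac|c_kP-T|\lesssim\rho^m|f|_\Ac$. As
$|c_1-c_2|\ge2\pi$, we conclude that
\begin{equation}\label{one}
\rho^{2-q}\sup_\Ac|P|^p\lesssim\rho^{2-\sigma p}\,(|f|_\Ac)^p .
\end{equation}

If $\sigma=0$, the right side for $\Ac=\Ac_i$ is
$\lesssim\int_{H_i}M(f\chi_X)^p$. The lemma then follows from the maximal
theorem.

Let $\sigma>0$. The middle circle of $\Ac$ meets $\Om$, so
$|\Ac\cap\Om|\gtrsim\rho^2$ by Proposition \ref{reg}. Since $f$ vanishes on
this set, the right side of \eqref{one} is
$$
\lesssim\rho^{-2-\sigma p}\int_\Ac\int_\Ac|f(z)-f(w)|^p\,dz\,dw .
$$
The sets $H_i$ are disjoint, so a point lies in boundedly many $\Ac_i$ of each
dyadic size. Therefore the sum of $\rho_i^{-2-\sigma p}$ over the annuli
containing both $z$ and $w$ is $\lesssim|z-w|^{-2-\sigma p}$. This proves the
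lemma.\bx

Let us estimate $[g]_{\sigma,X}$. Put $\delta(z):=\min(|z-a|,|z-b|)$. Then
$$
|\nabla^j\theta_{ab}|\lesssim\delta^{-j}\min(1,r/\delta),\qquad j\ge1.
$$
Suppose that $|g|+\delta|\nabla g|\lesssim h(\delta)$ wherever
$\delta\ge\frac12\inf_X\delta$, with $h$ comparable at comparable arguments.
For pairs with $|z-w|\le\delta(z)/2$ we use the bound on $\nabla g$. For the
other pairs we have $|z-w|\ge\delta(w)/3$ as well, and we use the bound on $g$.
This gives
$$
[g]^p_{\sigma,X}\lesssim\int_Xh(\delta)^p\,\delta^{-\sigma p}\,dz .
$$

We apply this twice. First let $P=1$ and $d(a),d(b)\le2r$. We can take
$h=\delta^{-m}\min(1,r/\delta)$. Since $q+p>2$, every admissible family
satisfies
\begin{equation}\label{A1}
\sum_i\rho_i^{2-q}\lesssim\Phi(a,b):=
\int_{d(a)}^{4r}\rho^{1-q}d\rho+\int_{d(b)}^{4r}\rho^{1-q}d\rho .
\end{equation}
Note that $r^{2-q}\lesssim\Phi(a,b)$.

Next let $P=({\rm Re}(z-a))^{m-1}$ and $d(a)\approx d(b)\approx r$. Now
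$\delta\gtrsim r$ on $X$, and we can take $h=r\delta^{-2}$. So every admissible
family of annuli centered at $a$ satisfies
\begin{equation}\label{A2}
\sum_i\rho_i^{2-tp}\lesssim r^{2-tp}.
\end{equation}

Let $\Wc$ be the family of those Whitney squares of $\R^2\setminus\overline\Om$
which contain a point with $d\le1$. On $W\in\Wc$ we have
$\diam W\le d\le5\diam W$ and $d\le3$. For an arc $\gamma\subset D$, let
$\Wc(\gamma)$ be the set of $W\in\Wc$ which meet $\gamma$.

\begin{proposition}\label{chain}
Let $a,b\in D$ and $d(a),d(b)\le\min(2,2r)$. Let $\gamma$ be the geodesic of
$D$ from $a$ to $b$, and put $L:=\max(r,\min(1,\diam\gamma))$. Then
$$
\int_r^L\rho^{1-q}d\rho+\sum_{W\in\Wc(\gamma)}\ell_W^{2-q}\lesssim\Phi(a,b).
$$
\end{proposition}
{\bf Proof.} If $L>r$, then by \eqref{GH} every curve in $D$ from $a$ to $b$
leaves $B(a,L/(3C_0))$. So the annuli $\Ac(a,2^jr)$ with $j\ge2$ and
$2^{j+2}r\le L/(3C_0)$ are separating. They are disjoint, hence admissible, and
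\eqref{A1} bounds the integral.

For $W\in\Wc(\gamma)$ choose $z_W\in W\cap\gamma$ and put
$\rho_W:=2C_0d(z_W)\approx\ell_W$. If $a,b\notin B(z_W,4\rho_W)$, then
$\Ac(z_W,\rho_W)$ is separating by Theorem \ref{geo}(i). These annuli form an
admissible family, with $H_W={\rm int}\,W$. So \eqref{A1} bounds their
contribution.

Of the remaining squares there are boundedly many of each size. Their sides
satisfy $\min(d(a),d(b))\lesssim\ell_W\le3L$. Hence they contribute at most
$C\Phi(a,b)+C\int_r^L\rho^{1-q}d\rho$.\bx

\begin{corollary}\label{John}
Let $q>2$. Then:

(i) every $a\in D$ with $d(a)\le1$ can be joined to a point with $d=1$ by an
arc $\gamma_a\subset D$ such that $\diam\gamma_a[a,z]\le C_1d(z)$ for all
$z\in\gamma_a$;

(ii) the geodesic of $\Om$ joining $x$ and $y$ has diameter $\lesssim|x-y|$.
\end{corollary}
{\bf Proof.} (i) Fix $b\in D$ with $d(b)=2$. Let $\gamma_a$ be the part of the
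geodesic $\gamma$ from $a$ to $b$ up to its first point with $d=1$. For each
$z'\in\gamma_a$, Proposition \ref{chain} gives
$$
\sum_{W\in\Wc(\gamma[z',b])}\ell_W^{2-q}\lesssim d(z')^{2-q}.
$$
Since $q>2$, it follows that $d(z')\lesssim d(z)$ whenever $z'$ precedes $z$ on
$\gamma_a$. Taking for $z'$ the first point of $\gamma_a$ in a square of a
given size, we see that $\gamma_a$ meets boundedly many squares of that size.
Thus $\gamma_a[a,z]$ is covered by squares of side $\lesssim d(z)$, boundedly
many of each size. This proves (i).

(ii) Let $r:=|x-y|<1$. Suppose that every curve in $\Om$ from $x$ to $y$ leaves
$B(x,Nr)$, where $N>2$. Apply Lemma \ref{sep} with $G=\Om$,
$Y=\Sph\setminus\overline B(x,r)$ and $Y'=\Sph\setminus B(x,Nr)$. It gives two
points of $D$ outside $B(x,Nr/2)$ which cannot be joined in $D\cap Y$.

The set $D\cap\{d\ge1\}$ lies in $Y$. It is connected, because $\diam\Om=1$, so
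that the ray pointing away from $x$ joins each of its points to $\infty$ within
the set. Hence one of the two points, say $a$, has $d(a)<1$, and $\gamma_a$
meets $\overline B(x,r)$ at some point $z$. Then
$Nr/2-r\le C_1d(z)\le C_1r$. So $N$ is bounded, and (ii) follows from Theorem
\ref{geo}(ii).\bx

\SECT{5. Necessity: proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.}{5}

{\bf Proof of Theorem \ref{T1}.} Regularity is Proposition \ref{reg}. Since
$q\ge tp>2$, Corollary \ref{John} applies. Put $\alpha:=(tp-2)/(p-1)$.

Let $\gamma$ be the geodesic of $\Om$ from $x$ to $y$, and let $r:=|x-y|$. By
$\Cc(\gamma)$ we denote the family of dyadic squares $Q$ which contain a point
$z_Q\in\gamma$ with $d(z_Q)\le\ell_Q$. The main step is the inequality
\begin{equation}\label{main}
\sum_{Q\in\Cc(\gamma),\ \ell_Q\le\lambda}\ell_Q^\alpha\lesssim\lambda^\alpha,
\qquad\lambda\ge r/2 .
\end{equation}

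Put $\Lambda:=C_0+C_1+1$, and let $\ve\in(0,1)$ be a small constant. Let $\Cc'$
be the finite family of $Q\in\Cc(\gamma)$ with $\ell_Q\le\ve r$ and
$x,y\notin B(z_Q,3\Lambda\ell_Q)$. Since $\diam\gamma\lesssim r$, the family
$\Cc(\gamma)\setminus\Cc'$ has boundedly many members of each size. So it is
enough to show that
$$
\Sigma:=\sum_{Q\in\Cc'}\ell_Q^\alpha\lesssim r^\alpha .
$$

{\it Step 1. A jump for each square.} Let $Q\in\Cc'$ and $\ell:=\ell_Q$. By
Theorem \ref{geo}(i), every curve in $\Om$ from $x$ to $y$ meets
$Y':=\overline B(z_Q,C_0\ell)$. Take $Y:=B(z_Q,3\Lambda\ell)$ in Lemma
\ref{sep}. We get two points of $D\cap B(z_Q,(C_0+1)\ell)$ at which
$\theta_{xy}-\tth_{xy}$ has different values. If one of them has $d<\ell$, we
move it along the arc of Corollary \ref{John}(i) until $d=\ell$. This does not
change the value. We thus obtain $a,b\in D\cap B(z_Q,\Lambda\ell)$ with
\begin{equation}\label{ab}
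d(a),d(b)\ge\ell,\qquad
(\theta_{xy}-\tth_{xy})(a)\ne(\theta_{xy}-\tth_{xy})(b).
\end{equation}

Let $\tth_{ab}$ be the principal branch of $\arg\frac{z-a}{z-b}$ outside
$\overline B(z_Q,\Lambda\ell)$. For disjoint paths from $x$ to $y$ and from $a$
to $b$, consider
$$
-{\rm Im}\int_x^y\int_a^b\frac{dw\,dz}{(z-w)^2}.
$$
This number equals the increment of $\arg\frac{z-a}{z-b}$ along the first path,
and also the increment of $\arg\frac{w-x}{w-y}$ along the second. Taking the
first path in $\Om$ and the second in $D$, we get
$$
\theta_{ab}(y)-\theta_{ab}(x)=\theta_{xy}(b)-\theta_{xy}(a).
$$
Taking the first path outside $Y$ and the second along $[a,b]$, we get the same
identity for $\tth_{ab}$ and $\tth_{xy}$. So, by \eqref{ab},
$\theta_{ab}-\tth_{ab}$ has different values at $x$ and $y$.

Let $\varphi$ be a smooth cut-off function at scale $\ell$, equal to $1$ on
$B(z_Q,\frac32\Lambda\ell)$ and supported in $B(z_Q,2\Lambda\ell)$. Put
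$$
v_Q:=\pm\big(\theta_{ab}-(1-\varphi)\tth_{ab}\big),\qquad
P_Q(z):=\frac{({\rm Re}(z-z_Q))^{m-1}}{(m-1)!}.
$$
The function $v_Q$ is smooth near $\overline\Om$ and constant near each of the
points $x,y$. We choose the sign so that $v_Q(y)-v_Q(x)\ge2\pi$.

The gradient $\nabla v_Q$ extends smoothly to $\R^2\setminus\{a,b\}$ and
vanishes outside $B(z_Q,2\Lambda\ell)$. Since $\nabla^mP_Q=0$, the function
$\nabla^m(v_QP_Q)$ involves only derivatives of $v_Q$. Cutting it off near $a$
and $b$, and using \eqref{ab}, we see that on $\Om$ it coincides with a smooth
function $g_Q$ on $\R^2$ such that
\begin{equation}\label{atom}
{\rm supp}\,g_Q\subset B(z_Q,2\Lambda\ell),\qquad
|g_Q|+\ell|\nabla g_Q|\lesssim1/\ell .
\end{equation}

{\it Step 2. The sum of the jumps.} Put
$$
u:=\sum_{Q\in\Cc'}\ell_Q^\alpha v_QP_Q,\qquad
g:=\sum_{Q\in\Cc'}\ell_Q^\alpha g_Q .
$$
Let $g_j$ be the part of $g$ with $\ell_Q=2^{-j}$. By \eqref{atom},
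$$
\|g_j\|_{L_p}+2^{-j}\|\nabla g_j\|_{L_p}\lesssim\omega_j,\qquad
\omega_j^p:=\sum_{\ell_Q=2^{-j}}\ell_Q^{\alpha p+2-p}.
$$
Hence $\|g(\cdot+h)-g\|_{L_p}\lesssim\sum_j\min(1,2^j|h|)\,\omega_j$. As
$0<\sigma<1$ and $\alpha p+2-tp=\alpha$, Young's inequality for sequences gives
$$
[\nabla^mu]^p_{\sigma,\Om}\le[g]^p_{\sigma,\R^2}
\lesssim\sum_j2^{j\sigma p}\omega_j^p=\Sigma .
$$

Let $F$ be the extension of $u$ from Lemma \ref{hom}. Put
$V:=\partial_1^{m-1}F$ and $A:=(\nabla V)_{\Om\cap B(x,2r)}$. Since $tp>2$, the
function $V$ is continuous. The Morrey embedding on $B(x,2r)$, regularity and
\eqref{osc} give
$$
|V(y)-V(x)-A\cdot(y-x)|\lesssim r^{t-2/p}\,\Sigma^{1/p}.
$$
By construction $V(y)-V(x)\ge2\pi\Sigma$. By regularity and \eqref{atom},
$$
r|A|\lesssim r^{-1}\sum_{Q\in\Cc'}\ell_Q^{\alpha+1}\le\ve\Sigma ,
$$
with a constant independent of $\ve$. For small $\ve$ we obtain
$\Sigma^{1-1/p}\lesssim r^{t-2/p}=r^{\alpha(1-1/p)}$. This proves \eqref{main}.

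{\it Step 3. The index.} The family $\Cc(\gamma)$ is closed under passing to
parents. Let $K'\in\Cc(\gamma)$, and let $x',y'$ be the first and last points
of $\gamma$ in $K'$. Every $Q\in\Cc(\gamma)$ with $Q\subset K'$ belongs to
$\Cc(\gamma[x',y'])$. So \eqref{main}, applied to this geodesic with
$\lambda=\ell_{K'}$, verifies the hypothesis of Lemma \ref{self}.

Now $\gamma$ meets boundedly many dyadic squares $K$ with $r\le\ell_K<2r$.
Applying the lemma in each of them, we find $\beta\in[0,\alpha)$, independent
of $x$ and $y$, such that for $\rho\le r$ the family $\Cc(\gamma)$ has
$\lesssim(r/\rho)^\beta$ members with $\rho\le\ell_Q<2\rho$. These squares
cover $\{z\in\gamma:d(z)\le\rho\}$. Subarcs of geodesics are geodesics, so
every geodesic of $\Om$ is a $(\beta,C)$-arc. Hence $\beta(\Om)<\alpha$.\bx

{\bf Proof of Theorem \ref{T2}.} We consider two cases.

{\it Case 1: $m=1$.} Then $q=2$, and Proposition \ref{chain} bounds the number
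of squares in $\Wc(\gamma)$. Each of them has bounded hyperbolic diameter, and
so does the compact set $D\cap\{d\ge1\}$. Hence the hyperbolic distance in $D$
satisfies
$$
h_D(a,b)\lesssim1+\log\Big(1+\frac{|a-b|}{d(a)}\Big)
+\log\Big(1+\frac{|a-b|}{d(b)}\Big)
$$
whenever $d(a),d(b)\le2$. (If $d(a)$ or $d(b)$ exceeds $2|a-b|$, this is
trivial.) The rest of $D$ is hyperbolically bounded. So the same inequality
holds for all pairs of points in a bounded M\"obius image of $D$. By the
theorem of Gehring and Osgood \cite{GO}, see also \cite{GH}, this image is a
quasidisk. Therefore $\Om$ is a quasidisk.

{\it Case 2: $m\ge2$.} Now $q>2$, so Corollary \ref{John} applies. We claim
that any $a,b\in D$ with $r:=|a-b|\le1$ can be joined in $D$ by a curve of
diameter $\lesssim r$.

If the segment $[a,b]$ does not lie in $D$, then $d(a),d(b)\le r$. Move $a$ and
$b$ along $\gamma_a$ and $\gamma_b$ to points $a',b'$ with $d=r$. If
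$r':=|a'-b'|<r$, we join these by a segment. Otherwise $r'\approx r$. Suppose
that every curve in $D$ from $a'$ to $b'$ leaves $B(a',Nr')$. Then the annuli
$\Ac(a',2^jr')$ with $j\ge2$ and $2^{j+2}\le N$ form an admissible family for
the pair $a',b'$. By \eqref{A2}, the sum of $2^{j(2-tp)}$ over these $j$ is
bounded. Since $tp\le2$, it follows that $N$ is bounded, and the claim is
proved.

Let $\zeta,\zeta'\in\partial\Om$ be close to each other. Approach them by
sequences of points at geometrically decreasing distances, and concatenate the
curves given by the claim and by Corollary \ref{John}(ii). This produces a
crosscut of $D$ and a crosscut of $\Om$, both joining $\zeta$ to $\zeta'$ and
both of diameter $\lesssim|\zeta-\zeta'|$. Their union is a Jordan curve which
encloses one of the two arcs of $\partial\Om$ between $\zeta$ and $\zeta'$.
That arc has diameter $\lesssim|\zeta-\zeta'|$. This is Ahlfors' three point
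condition, so $\Om$ is a quasidisk \cite{GH}.\bx

{\bf Proof of Theorem \ref{T3}.} Here $1<q<2$, and we must verify \eqref{ext}.
Put $r:=|a-b|$. If $d(a)$ or $d(b)$ exceeds $2r$, the segment $[a,b]$ will do.
So assume that $d(a),d(b)\le2r$.

First let $a,b\in D$ and $r\le r_0$, where $r_0$ is small. Then
$\Phi(a,b)\lesssim r^{2-q}$, and Proposition \ref{chain} gives $L\lesssim r$.
For small $r_0$ this means that the geodesic $\gamma$ has diameter $\lesssim r$
and is covered by $\Wc(\gamma)$. The part of $\gamma$ in a square $W$ has
bounded hyperbolic length, and hence Euclidean length $\lesssim\ell_W$. Thus
$$
\int_\gamma d(z)^{1-q}|dz|\lesssim\sum_{W\in\Wc(\gamma)}\ell_W^{2-q}
\lesssim r^{2-q}.
$$
Since $q<2$, concatenation along geometrically convergent sequences extends
this estimate to endpoints on $\partial\Om$, after decreasing $r_0$.

Finally let $r>r_0$. Join $a$ and $b$ by segments to nearest points of
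$\partial\Om$. The integral over these segments is $\lesssim r^{2-q}$. Any two
points of the continuum $\partial\Om$ are connected by a bounded number of
steps of length at most $r_0$ within $\partial\Om$. Applying the previous
estimate to each step, we obtain \eqref{ext}.\bx

{\bf Proof of Corollary \ref{Cor}.} By Theorem \ref{T2}, it is enough to show
that a bounded simply connected $W^m_p$-extension domain is a Jordan domain.
Let $x\in\Om$ and $\ve>0$. Let $U$ be the component of $\Om\cap B(x,\ve)$
containing $x$, and take $\varphi\in C_0^\infty(B(x,\ve))$ with $\varphi(x)=1$.
The function $\varphi\chi_U$ has an extension of norm at most $C(\ve)$. Since
$mp>2$, this extension is H\"older continuous, uniformly in $x$. So every
$y\in\Om$ with $|y-x|<\delta(\ve)$ lies in $U$. Thus $\Om$ is uniformly locally
connected, and therefore it is a Jordan domain \cite[Chapter VI]{N}.\bx

\end{document}
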